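\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}

\title[Exact namespaces for renaming]{The Borsuk-Ulam-property, Specht modules\\ and exact namespaces for wait-free renaming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In the renaming problem $n$ asynchronous processes must choose distinct names from $\{1,\ldots,M\}$. The least possible value $M(n)$ was known for prime powers and their successors, where it is $2n-1$ or $2n-2$. We introduce a number $d(n)$, read off from the digits of $n$ in prime bases, and prove that $M(n)\geq 2n-d(n)$, with equality unless $d$ is smaller at one of the numbers just below $n$. In particular $M(ap)=2ap-2a+1$ for every $a$ and almost all primes $p$.
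\end{abstract}
\maketitle

\section{Introduction}

Many impossibility results in distributed computing are theorems about labelled triangulations. The renaming problem of Attiya, Bar-Noy, Dolev, Peleg and Reischuk \cite{abdpr} is one of the oldest examples. It asks for the least number $M(n)$ of names that $n$ processes need in order to give themselves distinct names without waiting for each other.

For some time the answer was believed to be $2n-1$. Casta\~neda and Rajsbaum \cite{cr} discovered that this is correct exactly for prime powers, and that one name can be saved otherwise. Attiya, Casta\~neda, Herlihy and Paz \cite{achp} showed that no second name can be saved if $n-1$ is a prime power. To our knowledge these are the only published exact values.

A similar role of prime powers is familiar from topological combinatorics. De Longueville and \v Zivaljevi\'c \cite{dlz} proved that a Borsuk-Ulam theorem for a group is equivalent to a statement about symmetric labellings. The theorem for $(\mathbb Z_p)^e$ forbids certain labellings, and where the theorem fails, simplicial approximation produces one.

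In this article, where simplicial approximation also produces labellings, we compute $M(n)$ exactly for infinite families of $n$ in which the number of saved names is arbitrarily large. We do not determine $M(n)$ for every $n$. The smallest case left open is $n=22$.

\medskip {\bf Outline of the paper.} We first recall the combinatorial form of renaming, and then state the main theorem together with a scheme for its proof. The lower bound comes from the cohomology of $(\mathbb Z_p)^e$. For the upper bound we show that certain Specht modules have no trivial composition factor, use this to remove all obstructions to a solution up to homotopy, and turn that solution into a labelling. We close with exact values and with what remains open.

\section{The renaming problem and its labellings}

The processes have distinct identifiers, which they may only compare. They communicate through read/write registers. Every process that keeps running must choose a name in $[M]=\{1,\ldots,M\}$, whatever the others do, and the chosen names must be distinct.

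\begin{defn}
An \emph{$(n,M)$-labelling} consists of subdivisions $P_m$ of the simplex with vertex set $[m]$, for $1\le m\leq n$, in which every vertex has a color in $[m]$ and a label in $[M]$. The colors on each simplex are distinct, and so are the labels. Every increasing injection $\iota:[m']\to[m]$ identifies $P_{m'}$ with the corresponding face of $P_m$, preserving labels and changing colors by $\iota$.
\end{defn}

The anonymous computability theorem translates protocols into labellings, see also \cite{cr,kozlov}.

\begin{thm*}[Herlihy \& Shavit \cite{hs}]
$M(n)$ is the least $M$ for which an $(n,M)$-labelling exists.
\end{thm*}

The known bounds are as follows.

\begin{thm*}[\cite{abdpr,cr,achp}]
Let $n\geq2$. If $n$ is a prime power, then $M(n)=2n-1$. Otherwise $M(n)\leq 2n-2$, with equality if $n-1$ is a prime power.
\end{thm*}

Letting one process run alone shows that $M(n)\geq M(n-1)+1$. Hence $M(n)\geq n+q-1$ for every prime power $q\leq n$.

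\section{The number $d(n)$ and a general scheme}

\begin{defn}
For a prime $p$ and $n=\sum_i n_ip^i$ with $0\leq n_i<p$, put
\[
d_p(n)=n_0+\sum_{i\geq1,\ n_i>0}(2n_i-1),\qquad d(n)=\min_p d_p(n),\qquad h(n)=n-d(n).
\]
\end{defn}

\begin{exam}
The number $d_2(n)$ is the binary digit sum, and $d_p(ap)=2a-1$ for $0<a<p$. For $n\ge 2$ we have $d(n)=1$ exactly if $n$ is a prime power.
\end{exam}

\begin{thm}\label{thm:main}
Let $n,j\geq1$.
\begin{enumerate}
\item[(a)] If $d(n)<j$, then $2n-j$ names do not suffice for $n$ processes.
\item[(b)] If $d(n-m)+\frac m2\geq j$ for all $0\leq m\leq n$, then $2n-j$ names suffice.
\end{enumerate}
In particular, $M(n)=2n-d(n)$ whenever $d(n)\leq d(n-m)+\frac m2$ for all $m$.
\end{thm}

Only the values $m<2j$ matter in (b). Its proof has three steps.

\begin{enumerate}
\item[\textit{i)}] Show that the modules in which obstructions live have no trivial composition factor.
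\item[\textit{ii)}] Construct solutions in the category of spectra, in highly connected families.
\item[\textit{iii)}] Pass from spectra to spaces, and from spaces to a labelling.
\end{enumerate}

Removing an obstruction one prime at a time goes back to \"Ozaydin \cite{ozaydin}. Digit sums occur in a related way in Vassiliev's bounds for root finding \cite{vassiliev}. We will need two properties of $d_p$.

\begin{lem}\label{lem:digits}
We have $d_p(n+1)\leq d_p(n)+1$, so $h$ is nondecreasing. If $p\mid n$ and $0\leq c\leq n$, then $d_p(n-c)\geq d_p(n)-\lceil c/2\rceil$.
\end{lem}

\begin{proof}
The first claim is clear if there is no carry. Otherwise the last digit loses $p-1\geq1$, and the only digit that grows contributes at most $2$ more.

For $p=2$ the second claim follows from $d_2(n)\leq d_2(n-c)+d_2(c)$ and $d_2(c)\leq\lceil c/2\rceil$. Let $p$ be odd. Subtracting $p$ from a multiple of $p$ lowers $d_p$ by at most $2$. For $p=3$, subtracting $6$ lowers it by at most $3$, as one sees from the three values of $n_1$. So subtracting $up$ lowers $d_p$ by at most $\lceil up/2\rceil$. Now write $c=up-v$ with $0\leq v<p$ and use $d_p(n-c)=d_p(n-up)+v$.
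\end{proof}

\section{The Borsuk-Ulam obstruction}\label{sec:lower}

We count simplices with signs, as in \cite{cr,chr}. A top simplex of $P_m$ has sign $+1$ or $-1$ according to the orientation given by its colors. Adjacent top simplices have opposite signs, and a top simplex with a facet on the boundary has the sign of that facet. For an injective word $\omega\in[M]^m$ let $c_m(\omega)\in\mathbb F_p$ be the signed number of top simplices in which color $i$ has label $\omega_i$ for all $i$. Put $c_0=1$. Cancelling along the facets that miss color $i$ gives
\begin{equation}\label{eq:marg}
\sum_{\omega_i}c_m(\omega_1,\ldots,\omega_m)=c_{m-1}(\omega_1,\ldots,\widehat{\omega_i},\ldots,\omega_m)\qquad(1\leq i\leq m\leq n).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
We show that \eqref{eq:marg} and $c_0=1$ imply $M\geq2n-d_p(n)$. If $c_1(a)\neq0$, then $c_{m+1}(a,\cdot)/c_1(a)$ is a system of the same kind for $n-1$ and $M-1$. Using this $n_0$ times we may assume $p\mid n$. Let $s=d_p(n)$.

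Let $\Bbbk$ be a field with $p^e>n$ elements and $G\cong(\mathbb Z_p)^e$ its additive group. Let $\Omega^l$ consist of the polynomials in $u_0,\ldots,u_l$ that are divisible by all $u_i-u_{i-1}$. With the usual coboundary and cup product, $\Omega$ is the free associative algebra on $u=u_0$ and $v=du=u_1-u_0$. The polynomial degree is the word length, and $g\in G$ acts by $u\mapsto u+g$. The words of length at most $n$ span a resolution $\Omega_{\leq n}$ of the trivial module $\Bbbk$.

In any resolution of $\Bbbk$ an invariant $s$-cocycle has a class in $H^s(G;\Bbbk)$, and maps of resolutions preserve this class. Consider the invariant cocycles
\[
\alpha_i=(u_1-u_0)^{p^i},\qquad
\beta_i=\sum_{0<l<p^i}\frac1p\binom{p^i}{l}(u_1-u_0)^l(u_2-u_1)^{p^i-l}.
\]
For odd $p$ the ring $H^*(G;\Bbbk)$ is the exterior algebra on $\alpha_0,\ldots,\alpha_{e-1}$ tensored with the polynomial algebra on $\beta_1,\ldots,\beta_e$. For $p=2$ it is the polynomial algebra on the $\alpha_i$ \cite[\S4]{cpsk}. Hence $z=\prod_{n_i>0}\alpha_i\beta_i^{n_i-1}$ has a nonzero class. It is an $s$-cocycle of word length $n$.

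A second resolution is $Q=\bigotimes_{a\in[M]}\langle1,t_a,dt_a\rangle$, where $g$ acts by $t_a\mapsto t_a+g$. Put $u(a)=t_a$ and $v(a)=dt_a$, and define $\Psi:\Omega_{\leq n}\to Q$ on words by
\[
\Psi(y_1\cdots y_m)=\sum_\omega c_m(\omega)\,y_1(\omega_1)\cdots y_m(\omega_m).
\]
This is a chain map with $\Psi(1)=1$, and it is equivariant by \eqref{eq:marg}. So $\Psi(z)\neq0$. A nonzero coefficient $f$ of the form $\Psi(z)$ is a translation invariant multilinear polynomial, homogeneous of degree $n-s$, in $M-s$ variables. If the monomial $t_J$ occurs in $f$, then $0\neq f(\mathbf 1_J)=f(\mathbf 1_J-\mathbf 1)=\pm f(\mathbf 1_{J^c})$. Therefore $|J^c|\geq n-s$, that is, $M-s\geq2(n-s)$.
\end{proof}

\section{Specht modules without trivial composition factor}

Now let $\Bbbk$ be algebraically closed of characteristic $p$. We write $\nabla_\mu(W)$ for the Schur module of $GL(W)$, and $\nabla(m)$ for the $m$-th symmetric power of the natural $SL_2$-module. A \emph{good filtration} has such modules as its factors. A module is \emph{tilting} if it and its dual have good filtrations.

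We use the following standard facts \cite[II.4, II.E]{jantzen}, \cite[Appendix]{donkin}. Tensor products and restrictions to Levi subgroups preserve good filtrations. There are no higher extensions of a tilting module by a module with a good filtration. The bounded derived category is the homotopy category of bounded complexes of tilting modules.

For a partition $\mu$ put $\bar\mu=(\mu_2,\mu_3,\ldots)$. We call $\mu_3+\mu_4+\cdots$ its \emph{tail}.

\begin{lem}\label{lem:cofree}
Let $0\neq e\in W$. As a module for the stabilizer of the line $\langle e\rangle$, the module $\nabla_\mu(W)$ embeds into
\[
I_\mu=\big(\Sym(W)[e^{-1}]\big)_{\mu_1}\otimes\nabla_{\bar\mu}(W/\langle e\rangle).
\]
The embedding is bijective on all weight spaces of $e$-degree at least $\mu_2$.
\end{lem}

\begin{proof}
The module $I_\mu$ is induced from the Levi subgroup, from the part of $\nabla_\mu(W)$ of $e$-degree $\mu_1$. This gives the map. It is injective because every nonzero submodule contains the highest weight vector. In $e$-degree $a$ the branching rule gives the shapes $\nu$ of size $|\mu|-a$ with $\mu_1\geq\nu_1\geq\mu_2\geq\nu_2\geq\cdots$. Pieri's rule gives the same list for $I_\mu$ without the condition $\nu_1\leq\mu_1$, which is automatic for $a\geq\mu_2$.
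\end{proof}

Let $W=V\oplus U$, where $U$ has a sufficiently long basis $u_1,u_2,\ldots$. For a module $X$ let $X^{(j)}$ be its $GL(U)$-weight space of weight $(1^j,0,\ldots)$. Let $C_j(X)$ be the part of this weight in the cochain complex $X\otimes\Lambda(U\otimes V^*)$ of the abelian Lie algebra $\Hom(U,V)$. Its term in degree $l$ is a sum of copies of $X^{(j-l)}\otimes(V^*)^{\otimes l}$.

If $V=\langle e\rangle$, then $C_j(I_\mu)$ is the multilinear part of the tensor product of a de Rham complex with $\nabla_{\bar\mu}(U)$. Hence
\begin{equation}\label{eq:acyclic}
H^l(C_j(I_\mu))=0\quad\text{unless } l=0 \text{ and } j=|\bar\mu|.
\end{equation}

\begin{lem}\label{lem:koszul}
Let $V=\langle e_0,e_1\rangle$, let $\mu$ be a partition of $M$ with tail less than $j$ and $2\mu_2\leq M-j$, and put $c=M-\mu_1$. Then the $SL(V)$-module $H^l(C_j(\nabla_\mu))$ is a sum of copies of $\nabla(M-2c+j)$. It vanishes unless $l\leq j-\lceil c/2\rceil$.
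\end{lem}

\begin{proof}
Nonnegative $SL(V)$-weights of the complex involve only $e_0$-degrees at least $(M-j)/2$. In these weights we may replace $\nabla_\mu$ by $I_\mu$, formed with $e=e_0$. Put $x=e_1/e_0$, and let $\xi_{0i},\xi_{1i}$ be the exterior generators belonging to $u_i$. The differential acts on the first factor of $I_\mu$ by $\sum_i(\xi_{0i}+x\xi_{1i})\,\partial/\partial(u_i/e_0)$, and on the second factor through the $\xi_{1i}$ alone. By the K\"unneth formula the cohomology is $\Bbbk[x]\otimes H^l(C')$, where $C'=C_j(\nabla_{\bar\mu}(\langle e_1\rangle\oplus U))$.

The upper unipotent subgroup of $SL(V)$ acts by translating $x$, and $1\otimes H^l(C')$ has weight $m=M-2c+j$. So all highest weight vectors of $H^l(C_j(\nabla_\mu))$ have weight $m$. This module therefore embeds into a sum of $\dim H^l(C')$ copies of $\nabla(m)$, and comparing nonnegative weights shows equality.

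Finally, $H^l(C')$ depends only on the $U$-degrees up to $j-l+1$. By Lemma~\ref{lem:cofree} for $\bar\mu$ and by \eqref{eq:acyclic}, it vanishes unless $j-l\geq c-\mu_3$. And $c-\mu_3\geq c/2$.
\end{proof}

Let $\delta(w)=\sum_{w_i>0}(2w_i-1)$, where now all base $p$ digits of $w$ are included. Then $d_p\leq\delta$.

\begin{lem}\label{lem:sl2}
Every $\nabla(m)$ has a finite resolution $\cdots\to X_1\to X_0$ by tilting modules with the following property. If $\nabla(\lambda)$ is a factor of $X_l$, then there is an integer $w\geq1$ with $\delta(w)\leq l+1$ and $|2w-m-2|\leq\lambda$.
\end{lem}

\begin{proof}
Write $\langle y\rangle=\nabla(y-1)$. For a factor $\langle z\rangle$ in the resolution of $\langle y\rangle$ the inequality reads $y+2-z\leq2w\leq y+z$. We use induction on $y=py_1+y_0$, where $0\leq y_0<p$. The superscript $F$ denotes the Frobenius twist, and $w_1$ denotes the number belonging to a factor $\langle z_1\rangle$ of a resolution that is already constructed.

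If $y_1=0$, then $\langle y\rangle$ is tilting and $w=1$ works. If $y_0=0$, then $\langle y\rangle=\langle p\rangle\otimes\langle y_1\rangle^F$. We twist the resolution of $\langle y_1\rangle$ and tensor it with $\langle p\rangle$. The factors are $\langle pz_1\rangle$, and $w=pw_1$ works.

For $0<b<p$ let $T_b$ be the indecomposable tilting module with factors $\langle p\pm b\rangle$. Then $T_b\otimes X^F$ is tilting if $X$ is, and there are exact sequences
\[
0\to\langle pz-b\rangle\to T_b\otimes\langle z\rangle^F\to\langle pz+b\rangle\to0.
\]
In the remaining case put $b_i=y_0$ for even $i$ and $b_i=p-y_0$ for odd $i$. Splicing gives a resolution of $\langle y\rangle$ whose $i$-th term is $T_{b_i}\otimes\langle y_1-i\rangle^F$ for $i<y_1$, and $\langle b_i\rangle$ for $i=y_1$. Replace the twisted modules by their resolutions.

A factor $\langle z\rangle$ coming from a term with $i<y_1$ has $z=pz_1\pm b_i$, and we take $w=pw_1+p\lfloor i/2\rfloor+(i\bmod2)$. For $i=y_1$ we take $w=pi/2+1$ if $i$ is even, and $w=p(i+1)/2$ if $i$ is odd. The inequalities for $2w$ follow by substitution from $1\leq y_0\leq p-1$. The bound on $\delta(w)$ holds because $\delta(pw_1)=\delta(w_1)$, adding $p$ raises $\delta$ by at most $2$, and adding $1$ to a multiple of $p$ raises it by $1$.
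\end{proof}

\begin{thm}\label{thm:specht}
Let $r\geq n-d_p(n)$, and let $\mu$ be a partition of $M=n+r$ with $\mu_2>r$. Then the Specht module $S^\mu$ has no trivial composition factor in characteristic $p$.
\end{thm}

\begin{proof}
We use induction on $n$. There is no such $\mu$ for $n\le 1$. Suppose that $p\nmid n$ and that $S^\mu$ has a trivial factor. The projective cover of the trivial $S_M$-module is a summand of the one induced from $S_{M-1}$. So $\mu$ arises by adding a box to some $\nu$ for which $S^\nu$ has a trivial factor. By induction $\nu_2\leq r$, so the box has content $r-1$. By the description of the blocks \cite[\S6.1]{jk} its content is $M-1$ modulo $p$. This gives $p\mid n$, a contradiction.

So let $p\mid n$, and put $t=n-r-2\leq d_p(n)-2$. Let $\dim V=2$, and let $\mathcal T$ be the image in $W^{\otimes M}$ of a primitive idempotent of $\Bbbk S_M$ that belongs to the trivial module. By Schur-Weyl duality $\mathcal T$ is an indecomposable tilting module, and the multiplicity of $\nabla_\mu$ in it is the multiplicity of the trivial module in $S^\mu$. If $\mu_2>r$ and $\mu$ has tail $j$, then $\mu_1-\mu_2\leq t-j$. It therefore suffices to prove for $0\leq j\leq t$:
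\begin{equation}\label{eq:clean}
\text{the tilting $SL(V)$-module $\mathcal T^{(j)}$ has no factor $\nabla(\lambda)$ with $\lambda\leq t-j$.}
\end{equation}
For fixed $j$ we call a tilting module without such factors \emph{clean}.

Let $\mathcal T_j$ be the part of $\mathcal T$ of $U$-degree $j$. Let $\varepsilon$ be the idempotent of the Schur algebra $S$ that projects onto the $U$-degrees at most $j$. The simple modules not killed by $\varepsilon$ form a coideal in the dominance order. Hence $\varepsilon\mathcal T$ is an indecomposable $\varepsilon S\varepsilon$-module \cite[Appendix, A4]{donkin}.

For $j=0$ this shows that $\mathcal T^{(0)}$ is a summand of the term $X_0$ in the resolution of $\nabla(M)$. A factor with $\lambda\leq t$ would give $w\in[n-t,n]$ with $d_p(w)\leq1$. But $d_p(w)\geq d_p(n)-t\geq2$.

Now let $j\geq1$, and assume \eqref{eq:clean} for all smaller values. Let $\mathcal T'\subset\mathcal T$ be the step of the good filtration whose factors are those with tail at least $j$. It vanishes in $U$-degrees below $j$. Put $R=(\mathcal T/\mathcal T')^{(j)}$. This is the term of degree $0$ in $C_j(\mathcal T/\mathcal T')$, and the other terms are clean by induction. Also by induction, all factors $\nabla_\mu$ of $\mathcal T/\mathcal T'$ have $\mu_2\leq r$, so Lemma~\ref{lem:koszul} applies to them. In the derived category $R$ is thus an iterated extension of shifted clean modules and of objects $\nabla(M-2c+j)[-l]$ with $l\leq j-\lceil c/2\rceil$.

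The term $X_l$ in the resolution of such a $\nabla(M-2c+j)$ is clean. Otherwise Lemma~\ref{lem:sl2} gives $w$ with $n-c-(t-j)\leq w\leq n-c$ and $d_p(w)\leq l+1$, whereas Lemma~\ref{lem:digits} gives
\[
d_p(w)\geq d_p(n)-\lceil c/2\rceil-(t-j)\geq j+2-\lceil c/2\rceil\geq l+2 .
\]
So $R$ is represented by a complex of tilting modules that is clean in degree $0$. The minimal tilting resolution of $R$ is a summand of this complex. Hence there is a surjection $X\to R$ from a clean module, whose kernel has a good filtration. The kernel of the projection $\pi:\mathcal T^{(j)}\to R$ has one too, so each of the two surjections lifts through the other. We obtain an endomorphism $\varphi_0$ of $\mathcal T^{(j)}$ that factors through $X$ and satisfies $\pi\varphi_0=\pi$.

The module $\mathcal T^{(j)}$ is a summand of a sum of copies of $V^{\otimes(M-j)}\otimes\Bbbk S_j$. So its identity equals $\sum_{g\in S_j}g\psi g^{-1}$ for some $SL(V)$-endomorphism $\psi$. The map $\varphi=\sum_gg\varphi_0\psi g^{-1}$ is $S_j$-equivariant, factors through a clean module, and satisfies $\pi\varphi=\pi$. Thus $1-\varphi$ induces a $GL(V)\times GL(U)$-endomorphism $\alpha$ of $\mathcal T_j=\mathcal T^{(j)}\otimes_{S_j}U^{\otimes j}$. Its image lies in $\mathcal T'$, because $\mathcal T^{(j)}$ generates $\mathcal T_j$. So the image is killed by all operators that decrease the $U$-degree.

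Since $\mathcal T$ is its own contravariant dual, the dual map $\alpha^*$ kills everything in $\mathcal T_j$ that comes from lower $U$-degrees. Extend $\alpha\alpha^*$ by zero to those degrees. By the triangular decomposition of $S$ we get an $\varepsilon S\varepsilon$-endomorphism of $\varepsilon\mathcal T$. It is not invertible, hence nilpotent. So $1-\alpha\alpha^*$ is invertible on $\mathcal T^{(j)}$, where it factors through a clean module. This proves \eqref{eq:clean}.
\end{proof}

Let $N$ be a finite set. We call a finitely generated $\mathbb ZS_N$-module \emph{$r$-negligible} if each of its simple subquotients is a composition factor of some $S^\mu\otimes\mathbb F_p$ with $\mu_2>r$. This class is closed under submodules, quotients and extensions. By the branching rule it is closed under induction from $S_{N'}$ to $S_N$ for $N'\subset N$.

The chessboard complex $\Delta_{k,N}$ has the partial injections from $[k]$ to $N$ as its simplices. For its rational homology, (b) below follows from the work of Friedman and Hanlon \cite{fh}.

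\begin{cor}\label{cor:negl}
\textup{(a)} If $r\geq h(|N|-r)$, then every $r$-negligible module with trivial action is zero.

\textup{(b)} If $r\leq|N|-k$, then $\tilde H_i(\Delta_{k,N};\mathbb Z)$ is $r$-negligible for $i\leq k-2$.
\end{cor}

\begin{proof}
Part (a) is Theorem~\ref{thm:specht}. For (b) it suffices to consider coefficients in $\Bbbk$, for every $p$. With $\dim V=1$ the augmented chain complex of $\Delta_{k,N}$ is $C_k(W^{\otimes N})$, and the top simplices sit in degree $0$. The bimodule $W^{\otimes N}$ is filtered by modules $\nabla_\mu\otimes Y_\mu$, where $Y_\mu$ has the composition factors of $S^\mu$. If $\mu_2\leq|N|-k$, then $C_k(\nabla_\mu)=C_k(I_\mu)$ by Lemma~\ref{lem:cofree}, and \eqref{eq:acyclic} applies.
\end{proof}

\section{Connected families of solutions}

From now on all limits and colimits are homotopy limits and colimits \cite{lurie}. A spectrum is \emph{$c$-connective} if its homotopy vanishes in degrees below $c$. For a spectrum $X$ with a map to the sphere spectrum $\mathbb S$ we write $\bar X$ for the fibre of that map.

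For finite sets $A,B$ let $D(A,B)$ be the space of $A$-tuples of points with pairwise disjoint supports in the simplex on $B$. For $|A|\leq|B|$ this cell complex is $(|B|-|A|-1)$-connected \cite{bss}. Such tuples can be composed by extending them linearly.

Fix $n$ and $M\geq n+h(n)$. We define a topological category $\mathcal R$. Its objects are triples $x=(m,T,N)$ with $T\subset[m]$, $0\leq m\leq n$, and $N$ a finite set, such that
\[
r:=|N|-(n-|T|)\quad\text{satisfies}\quad h(n-|T|)\leq r\leq M-n .
\]
One should think that $m$ processes have started, those in $T$ have decided, and $N$ is the set of free names. We call $m$ the \emph{level} of $x$ and put
\[
k=m-|T|,\qquad\rho=r-h(n-m)\geq0 .
\]
A morphism $(m',T',N')\to(m,T,N)$ is an increasing injection $\iota:[m']\to[m]$ with $T\subset\iota T'$, together with a point of $D((\iota T'\setminus T)\sqcup N',N)$. This space is empty if $r'>r$, and $(r-r'-1)$-connected otherwise. The automorphism group of $x$ is $S_N$. For a functor $X$ on $\mathcal R$ put
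\[
LX(x)=\colim_\sigma X(m,\,T\cup\dom\sigma,\,N\setminus\im\sigma),
\]
where $\sigma$ runs over the nonempty partial injections from $[m]\setminus T$ to $N$. The indexing poset is the face poset of $\Delta_{k,N}$.

\begin{prop}\label{prop:E}
There is a functor $E$ from $\mathcal R$ to spectra over $\mathbb S$ such that for all $x$:
\begin{enumerate}
\item[(A)] the homotopy groups of $\bar E(x)$ are $r$-negligible,
\item[(B)] the cofibre of $LE(x)\to E(x)$ is $k$-connective,
\item[(C)] $\bar E(x)$ is $\rho$-connective.
\end{enumerate}
\end{prop}

\begin{proof}
We use downward induction on the level $m$. Put $F(x)=\lim_\iota E(m',\iota T,N)$, where $\iota$ runs over the increasing injections $[m]\to[m']$ with $m<m'\leq n$, and the limit is taken over $\mathbb S$. Every morphism from $x$ to a higher level factors uniquely through one of these. So we have to construct $E$ on level $m$ together with a map $E\to F$. The limit is finite, hence $\bar F(x)$ has $r$-negligible homotopy.

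We go through the isomorphism classes of objects of level $m$ by increasing $r$, and for equal $r$ by increasing $k$. Noninvertible morphisms go forward in this order. We start with $E=0$. When $x$ is reached, put $e=\max(k,\rho)-1$, and let $G_x$ be the $e$-connective cover of the fibre of $E(x)\to F(x)$. Replace $E$ by the cofibre of
\[
\big(G_x\otimes\Sigma^\infty_+\Hom(x,-)\big)_{hS_N}\longrightarrow E .
\]
The map to $F$ extends, and the values at earlier objects do not change. Afterwards
\begin{equation}\label{eq:inj}
\pi_i\bar E(x)\to\pi_i\bar F(x)\quad\text{is injective for } i\geq e .
\end{equation}
So $E$ is built from \emph{cells} $(\Sigma G_y\otimes\Sigma^\infty_+\Hom(y,-))_{hS_{N'}}$, where $y=(m,T',N')$ and $\Sigma G_y$ is $\max(k',\rho')$-connective. All homotopy groups that occur are finitely generated.

We check (B) cell by cell. Only $T'\supset T$ matters. Then $L\Hom(y,-)(x)$ is the subcomplex of $D((T'\setminus T)\sqcup N',N)$ where some point indexed by $T'\setminus T$ is a vertex. The faces outside this subcomplex have dimension at least $|T'\setminus T|=k-k'$. Since $\Sigma G_y$ is $k'$-connective, (B) follows.

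Next, (C) at $x$ and (A) at the earlier objects imply (A) at $x$. For $i\geq e$ this is \eqref{eq:inj}, and for $i\leq\rho-2$ the group vanishes. For $i\leq k-2$, by (B), $\pi_i\bar E(x)$ equals $\pi_i$ of the fibre of $LE(x)\to\mathbb S$. This fibre is an extension of $\Sigma^\infty\Delta_{k,N}$ by $L\bar E(x)$. The homotopy of $L\bar E(x)$ is built from induced $r$-negligible modules. For $\Sigma^\infty\Delta_{k,N}$ we use Corollary~\ref{cor:negl}(b) and the Atiyah-Hirzebruch spectral sequence.

It remains to prove (C). The first object has $T=[m]$ and $\rho=0$. Here $\pi_{-1}\bar E(x)$ is a quotient of $\pi_0\mathbb S$ with trivial action, and it is negligible by \eqref{eq:inj}. So it vanishes by Corollary~\ref{cor:negl}(a), and (C) holds.

At any later moment, and for any $T\subset[m]$, let $\Lambda_T$ be the colimit of the current functor over the objects of level $m$ with $T'\supset T$. It is a spectrum over $\mathbb S$, built from the spectra $(\Sigma G_y)_{hS_{N'}}$ with $T'\supset T$. While the value $r$ is being treated, the map $E(x)\to\Lambda_T$ has a $\rho$-connective fibre for $x=(m,T,N)$ with this $r$. Indeed, each cell contributes a spectrum that is $(\rho'+r-r')$-connective, and $\rho'+r-r'=\rho$. So (C) holds at $x$ if $\bar\Lambda_T$ is $\rho$-connective.

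After the first object all $\bar\Lambda_T$ are $0$-connective. Attaching the cells for a given $r$ keeps them $\rho$-connective. We claim that afterwards $\pi_\rho\bar\Lambda_T=0$, which allows us to pass to $r+1$.

If there is an object $x=(m,T,N)$ with this $r$, then $\pi_\rho\bar E(x)\to\pi_\rho\bar\Lambda_T$ is onto and $S_N$-invariant. The target vanishes by (A) and Corollary~\ref{cor:negl}(a). If there is no such object, then $T\neq[m]$ and no cell with $T'=T$ has been attached so far. Checking cell by cell gives $\Lambda_T=\colim_{T'\supsetneq T}\Lambda_{T'}$. The indexing poset is contractible, so the same formula holds for $\bar\Lambda_T$. The claim follows by downward induction on $T$.
\end{proof}

\section{Admissible presheaves vs.\ labellings}

Let $K$ be a contravariant functor from the subsets of a finite set $S$ to spaces. We call $K$ \emph{admissible} if for every $T\subsetneq S$ the map
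\[
\colim_{T\subsetneq T'\subset S}K(T')\longrightarrow K(T)
\]
has $(|S\setminus T|-2)$-connected homotopy fibres. Let $B$ be a simplicial complex with a vertex coloring $\chi$ by $S$, not necessarily proper. A \emph{$K$-structure} on $B$ is a point of $\lim_{\sigma\in B}K(\chi(\sigma))$, where the empty simplex is included.

The next lemma is an analogue of the simplicial approximation step in \cite{dlz}. For discrete $K$ it is essentially in \cite{hs}, and the removal of bad simplices follows Hatcher and Wahl \cite{hw}.

\begin{lem}\label{lem:fill}
Let $K$ be admissible and $B$ a combinatorial ball of dimension $b<|S|$. Every proper coloring of $\partial B$ with a $K$-structure extends to a proper coloring with a $K$-structure on a subdivision of $B$ that does not change $\partial B$.
\end{lem}

\begin{proof}
We use induction on $|S|$, and first ignore properness. Passing to the fibres over the given point of $K(\emptyset)$, we may assume that $K(\emptyset)$ is a point. Then $|K|=\colim_{T\neq\emptyset}K(T)$ is $(|S|-2)$-connected. Represent $K$ by a Reedy fibrant diagram of topological spaces. As $\partial B$ is properly colored, its structure is represented by strictly compatible points $y_\sigma\in K(\chi(\sigma))$.

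Consider the set of pairs $(x,y)$, where $x$ lies in the simplex on $S$ and $y\in K(\operatorname{supp}x)$. Let $O_T$ be the subset where $x_i>0$ for all $i\in T$. We take the coarsest topology in which $x$ and the restriction maps $O_T\to K(T)$ are continuous. These maps are homotopy equivalences, and the $O_T$ are the intersections in an open cover. So this space is a model for $|K|$.

The points $y_\sigma$ define a map $\partial B\to|K|$, which extends to $f:B\to|K|$. Apply Zeeman's proof of relative simplicial approximation \cite{zeeman}. After a homotopy of $f$ fixed on $\partial B$, it gives a subdivision relative to $\partial B$ and an extension of $\chi$ such that $f$ maps the open star of each vertex $v$ into $O_{\{\chi(v)\}}$. The contractible open stars of the simplices $\sigma$ then map compatibly to the spaces $K(\chi(\sigma))$. This is a $K$-structure extending the given one.

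Call a nonempty simplex \emph{bad} if each of its colors occurs at least twice on it. Let $\sigma$ be a bad simplex of maximal dimension, and $T=\chi(\sigma)$. Then $\sigma$ is interior. By maximality its link is a sphere that is properly colored by $S\setminus T$. The cone over the link has dimension $b-\dim\sigma\leq|S|-2|T|<|S\setminus T|$.

The functor $K^T=K(T\cup-)$ is admissible on $S\setminus T$. For a complex $B'$ colored by $S\setminus T$, a $K$-structure on the join $\sigma*B'$ is the same as a $K^T$-structure on $B'$, since each simplex of the join lies in a smallest one containing $\sigma$. By induction we fill the link with a properly colored subdivision $B'$ of the cone, carrying such a structure. Now replace the star of $\sigma$ by $\partial\sigma*B'$. This removes $\sigma$ and creates no bad simplex. After finitely many steps the coloring is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
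Let $M=2n-j$. The hypothesis for $m=0$ gives $M\geq n+h(n)$, so Proposition~\ref{prop:E} applies. For an injection $\tau$ from $T\subset[m]$ to $[M]$, let $K(m,\tau)$ be the fibre over $1$ of
\[
\Omega^\infty E(m,T,[M]\setminus\im\tau)\longrightarrow\Omega^\infty\mathbb S .
\]
Here $\rho=m-j+d(n-m)\geq m/2$, and $K(m,\tau)$ is $(\rho-1)$-connected by (C). In particular $K(0,\emptyset)$ is nonempty. Put $K_m(T)=\coprod_{\dom\tau=T}K(m,\tau)$. These spaces are contravariant in $T$ and covariant for increasing injections.

We claim that $K_m$ is admissible. So we must show that $LK(m,\tau)\to K(m,\tau)$ is $(k-1)$-connected for $1\leq k\leq m$. By Freudenthal's theorem the natural maps $\Sigma^\infty_+K\to E$ on level $m$ have $(2\rho+1)$-connective cofibres. Since $k\leq2\rho$, property (B) gives $H_i(K,LK)=0$ for $i\leq k-1$.

The space $LK$ is a colimit of $(\rho-1)$-connected spaces over $\Delta_{k,N}$, and $|N|\geq k+\rho$. By \cite{blvz} this complex is connected if $k\geq2$, and simply connected if $k\geq3$, in which case $\rho\geq2$. For $k\geq3$ the claim thus follows from the Hurewicz theorem. For $k=2$ it follows because $\pi_1K$ is abelian, and for $k=1$ it is clear.

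Now we construct $P_m$ with a $K_m$-structure by induction on $m$, starting from a point of $K(0,\emptyset)$. The smaller $P_{m'}$ and their structures are compatible with all increasing injections. So they glue to a properly colored subdivision of the boundary of the simplex on $[m]$, with a $K_m$-structure. Lemma~\ref{lem:fill} extends it to $P_m$. The structure assigns to each simplex an injection $\tau$ from its colors to $[M]$, compatibly with faces. This is an $(n,M)$-labelling.
\end{proof}

\section{Exact values of $M(n)$}

\noindent {\bf Multiples of a prime.} The condition for equality in Theorem~\ref{thm:main} holds for almost all numbers $ap$ with fixed $a$.

\begin{cor}
For every $a\geq1$ we have $M(ap)=2ap-2a+1$ for all primes $p\leq x$, with $O_a(x/\log^2x)$ exceptions.
\end{cor}

\begin{proof}
For $p>a$ we have $d_p(ap)=2a-1$. So it suffices that $d_\ell(ap-m)\geq2a-1$ for all primes $\ell$ and all $0\leq m<4a$. For $\ell=p$ this holds once $p$ is large. If it fails for some $\ell\leq\sqrt{ax}$, then $ap-m$ is a sum of fewer than $2a$ powers of $\ell$. This excludes $O_a(x^{1/2}\log^{2a}x)$ primes $p$. If it fails for a larger $\ell\neq p$, then $ap-a'\ell=b$ with $a'$ and $b$ bounded in terms of $a$, and both are nonzero for large $p$. By Brun's sieve \cite{hr} each such equation has $O_a(x/\log^2x)$ solutions in primes.
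\end{proof}

\begin{exam}
We have $d(58)=d(57)=3$, and neither $56$ nor $55$ is a prime power. Hence $M(58)=113$. The earlier bounds were $110\leq M(58)\leq114$.
\end{exam}

\noindent {\bf Numbers just above a prime power.} Some condition on the predecessors of $n$ is necessary. For instance $d(15)=3$, but $27$ names do not suffice for $15$ processes.

\begin{prop}\label{prop:two}
If $q$ is a prime power and $n=q+2$, then $M(n)\geq2n-2$.
\end{prop}

\begin{proof}
Let $q$ be a power of $p$, and suppose that there is a $(q+2,2q+1)$-labelling. The ends of the path $P_2$ have different colors and the same label. So some interior vertex $v$ has neighbors with different labels $b\neq b'$. Split the $2q$ labels other than that of $v$ into sets $A\ni b$ and $B\ni b'$ of size $q$.

On the top simplices of $P_n$ that contain $v$, let $x$ indicate that the other one of the colors $1,2$ has its label in $A$. Let $y_1,\ldots,y_q$ do the same for the remaining colors, and let $\mathbb E$ denote the signed sum over these simplices. The cancellation that proves \eqref{eq:marg} shows that $\mathbb E[x\prod_{i\in I}y_i]$ depends only on $|I|$, and that $\mathbb E[x]=\pm1$. As $v$ is interior to $P_2$, it also shows that $\mathbb E$ vanishes on all monomials without $x$. Neither $A$ nor $B$ contains $q+1$ labels. Hence $\mathbb E[xy_1\cdots y_q]=0$ and
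\[
0=\mathbb E\Big[(1-x)\prod_i(1-y_i)\Big]=-\sum_{l=0}^q(-1)^l\binom ql\mathbb E[xy_1\cdots y_l]\equiv\mp1\pmod p ,
\]
a contradiction.
\end{proof}

Together with \cite{cr} this gives $M(n)=2n-2$ for every $n$ that is not a prime power and has the form $p^a+p^b$ with $a\neq b$, or $p^a+2$.

\section{Towards the exact namespace for all $n$}

Theorem~\ref{thm:main} locates all obstructions to saving $j$ names. A number $w$ with $d(w)<j$ is an obstruction, and if no such number lies in the interval $(n-2j,n]$, then $j$ names can be saved. What remains open is how far the influence of $w$ extends within these $2j$ steps. For the $n$ concerned we only have bounds, which are at worst
\[
\lfloor d(n)/2\rfloor\leq2n-M(n)\leq d(n),
\]
since $d(n-m)\geq\max(d(n)-m,0)$. Up to $n=58$ the undecided cases are $n=22,35,46,52,57$, and in each of them $M(n)$ is $2n-3$ or $2n-2$.

The term $m/2$ enters through Freudenthal's theorem, in the passage from spectra to spaces. Proposition~\ref{prop:two} shows that this passage really can cost a name. A formula for all $n$ will therefore have to include unstable obstructions that arise while only a few processes have started.

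\end{document}
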